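# Local Max-Cut in smoothed polynomial time on every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The FLIP algorithm improves a cut by moving one vertex at a time. For independent edge weights with densities at most $\phi$ on $[-1,1]$, the best bound known on arbitrary graphs is $\phi\, n^{O(\sqrt{\log n})}$ steps. We prove that FLIP takes $\phi\, n^{O(1)}$ steps in expectation, on every graph and from every initial cut, for a class of pivot rules that includes first improvement, cyclic scanning and uniformly random improvement. Thus Local Max-Cut can be solved in smoothed polynomial time on all graphs. The same holds for Local Max-2SAT and, for fixed $q$, for Local Max-$q$-Cut and pure Nash equilibria of $q$-strategy network coordination games. The proof adapts the witness method that Brunsch and Röglin used to count Pareto optima.

## 1. Introduction

A cut in a weighted graph is *locally maximal* if moving a single vertex cannot increase its weight. FLIP finds such a cut by making improving moves until none remains. A *pivot rule* chooses among the improving moves. The problem is PLS-complete, and FLIP needs exponentially many steps in the worst case under every pivot rule [SY91].

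In the smoothed model, an adversary chooses the graph and, for each edge, a density on $[-1,1]$ bounded by $\phi$. The weights are then drawn independently. It has been open whether FLIP, under any pivot rule, runs in polynomial time in this model on arbitrary graphs.

### Previous results

For arbitrary graphs, Etscheid and Röglin [ER17] proved the bound $\phi\, n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [CGVYZ20] improved it to $\phi\, n^{O(\sqrt{\log n})}$ and extended it to Boolean Max-2CSP. To our knowledge, this is the best previous bound for any pivot rule.

Polynomial bounds were known for:

- graphs of logarithmic maximum degree [ET11, GGM22];
- complete graphs, by Angel, Bubeck, Peres and Wei [ABPW17], with a better exponent in [BCC21];
- graphs of arboricity $O(\log^{1-\delta}n)$ for fixed $\delta>0$ [Sch24].

For Max-$q$-Cut [BCC21] and $q$-strategy network coordination games [BKM20], the known bounds on arbitrary graphs are quasipolynomial for fixed $q$.

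### New result

**Theorem 1.** *On every $n$-vertex graph, and from any initial cut, even one chosen after seeing the weights, FLIP takes at most $\phi\, n^{O(1)}$ steps in expectation under each of the following pivot rules:*

1. *move the first improving vertex in a fixed order;*
2. *scan the vertices cyclically;*
3. *move a uniformly random improving vertex;*
4. *move the improving vertex that was moved least recently, most recently, or least often;*
5. *choose an improving vertex with probability proportional to its gain;*
6. *use steepest ascent, with the gains compared after applying fresh multiplicative noise of inverse-polynomial size.*

This is a special case of Theorem 2 below, which treats all objectives with pairwise interactions over a fixed alphabet.

The earlier bounds hold even when an adversary who knows the weights chooses every move. Ours does not. The stronger conjecture that *every* improving sequence has polynomial length remains open, and exact steepest ascent is also not covered. Our exponent is large, and we have not optimized it.

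### Method

The analyses in [ER17, CGVYZ20] take a union bound over move sequences. A sequence costs about $\log n$ bits per step, while the probability that it makes little progress is controlled by the rank of an associated matrix. This rank can be much smaller than the length.

Brunsch and Röglin [BR15], building on Moitra and O'Donnell [MO12], avoid a similar union bound when counting Pareto optima. A witness procedure reconstructs the relevant solution from a short certificate and from *partial* information about the random coefficients. The information is chosen so that the remaining randomness still makes the event in question unlikely.

We use the same scheme to reconstruct a slow stretch of a FLIP run. Our partial information is the vector of all weights **modulo a small number $\Delta$**. An integer combination of weights that is known to be small can be computed exactly from these residues. As a result, a stretch whose linear relations have rank $r$ has a certificate of $O(r\log n)$ bits, even when its length is far greater than $r$. The unrevealed quotients of the weights by $\Delta$ make each certificate valid with probability at most $(\phi\Delta)^r$.

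The proof is self-contained.

## 2. The general theorem

### Instances

There are $n$ variables with values in $[q]$, where $q\ge2$, and $m\ge 1$ *terms*. Term $e$ has a *scope* of one or two variables and a function $f_e:[q]^n\to\{0,1\}$ that depends only on its scope. Different terms may have the same scope. Writing $f=(f_e)_{e\in[m]}$, the objective is

$$H(\sigma)=w\cdot f(\sigma).$$

The weights $w_e\in[-1,1]$ are independent, with densities at most $\phi$. In particular, $\phi\ge 1/2$.

A *move* $\mu=(v,a,b)$, with $a\ne b$, changes variable $v$ from $a$ to $b$. It is *available* in state $\sigma$ if $\sigma(v)=a$. Its *gain vector* and *gain* are

$$\gamma_\mu(\sigma)=f(\sigma^{v\to b})-f(\sigma^{v\to a})\in\{0,\pm1\}^m,\qquad g_\mu(\sigma)=w\cdot\gamma_\mu(\sigma),$$

where $\sigma^{v\to b}$ is $\sigma$ with $v$ set to $b$. A move is *improving* if it is available and has positive gain.

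In step $t=0,1,\dots$, FLIP executes an improving move $\mu_t$ in state $\sigma_t$. The initial state may be any measurable function of $w$. No state repeats, so there are fewer than $q^n$ steps.

Throughout, put

$$N=n+m+q,\qquad L=(2qn)^2<N^4 .$$

### Pivot rules

A rule may use a random *seed* that is independent of $w$. Fix $c\ge1$. We consider two classes of rules.

**Local priority rules.** A *history of length $t$* is a sequence of states $\sigma_0,\dots,\sigma_t$ connected by moves. A priority rule assigns to each seed and history a linear order on all moves, and executes the first improving move in that order.

The rule is *$c$-local* if the following holds for every seed, every $t$ and every nonempty set $S$ of variables. The histories of length $t$ can be labelled with at most $N^{c|S|}$ labels so that:

- the label determines $\sigma_t|_S$;
- if the history is extended by fewer than $L$ moves of variables in $S$, then the label and these moves determine the resulting order on the moves of variables in $S$.

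Rules 1–4 of Theorem 1, with ties broken in a fixed order, are $6$-local. Besides $\sigma_t|_S$, the label records the following.

| Rule | Additional information in the label |
|---|---|
| Fixed order | Nothing |
| Uniformly random | Nothing, since the seed gives a fresh random order for each step |
| Cyclic | The last variable moved, if any |
| Least or most recently moved | The recency order on $S$ |
| Least often moved | The order of the move counts on $S$, and the consecutive gaps truncated at $L$ |

In the last case, a gap of at least $L$ cannot close in fewer than $L$ moves.

**Noisy greedy rules.** The seed consists of independent real random variables $\xi_{t,\mu}$ with densities at most $N^c$. A *$c$-noisy greedy rule* executes the improving move with the largest *score*

$$\ln g_\mu(\sigma_t)+\xi_{t,\mu},$$

with ties broken in a fixed order. For these rules, the label of a history is just $\sigma_t|_S$.

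Standard Gumbel noise gives rule 5. Rule 6 means noise uniform on $[0,N^{-c}]$ for a fixed $c$. Under rule 6, every step achieves at least a $1-N^{-c}$ fraction of the largest available gain.

**Theorem 2.** *There is an absolute constant $C$ such that, under every $c$-local priority rule and every $c$-noisy greedy rule, the expected number of steps of FLIP is at most $\phi\,N^{Ccq^3}$.*

Taking $f_{uv}=\mathbf 1[\sigma(u)\ne\sigma(v)]$ gives Max-$q$-Cut, and $q=2$ gives Theorem 1. Taking one term per constraint gives Max-2SAT and Max-Directed-Cut.

In a network coordination game, both ends of an edge $uv$ receive the payoff $A_{uv}(\sigma(u),\sigma(v))$, and all payoff entries are perturbed independently. Take one indicator term per entry. Then FLIP is better-response dynamics and its local optima are the pure Nash equilibria. For fixed $q$, these dynamics therefore converge in smoothed polynomial time on every graph under the rules above.

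## 3. Windows and their linear relations

A *window* is a nonempty interval of steps of the run. Let $S$ be the set of variables moved in it. Its *trace* consists of $S$, the values on $S$ at the start of the window, and the sequence of moves. The trace omits the values outside $S$.

**Lemma 3.** *Any $L$ consecutive steps contain a window in which at least $|S|/(4q)$ variables move at least $q$ times each.*

*Proof.* Let $D=4q^2$, and let $h\ge1$ be minimal with $(2q)^h\ge n$. Then $D^h\le L$. Divide the first $D^h$ steps recursively into $D$ equal parts. For an interval $I$ of the resulting tree, let $k(I)$ be the number of variables moved in $I$.

Some non-leaf interval $I$ satisfies

$$\sum_{I'\text{ child of }I}k(I')\ \ge\ 2q\,k(I). \tag{1}$$

Otherwise, induction would give $k(I)>(2q)^j$ for each interval of length $D^j$ with $j\ge1$. This is impossible for $j=h$.

Variables that move in fewer than $q$ children of $I$ contribute at most $q\,k(I)$ in total to the left side of (1). Every other variable contributes at most $D$. So at least $q\,k(I)/D=k(I)/(4q)$ variables move in at least $q$ children. ∎

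Call a window as in Lemma 3 *dense*.

We will repeatedly use one observation. Let $\mu$ be a move of $v\in S$, and let $s,t$ be steps of the window.

> **(∗)** The vector $\gamma_\mu(\sigma_t)-\gamma_\mu(\sigma_s)$ is supported on terms with scope $\{v,u\}$, where $u\in S\setminus\{v\}$. It is determined by $\sigma_s|_S$ and $\sigma_t|_S$.

Indeed, a term not involving $v$ contributes zero to both gain vectors. A term with scope $\{v\}$, or with scope $\{v,u\}$ for some $u\notin S$, contributes equally to both.

For $v\in S$, let $Y_v\subset\mathbb Z^m$ consist of the following *relations*:

- the differences $\gamma_\mu(\sigma_t)-\gamma_\mu(\sigma_s)$, where steps $s$ and $t$ of the window execute the same move $\mu$ of $v$;
- the *cycle sums* $\sum_t\gamma_{\mu_t}(\sigma_t)$, taken over a nonempty sequence of successive moves of $v$ in the window that returns $v$ to the value it had before them.

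Cycle sums come from [ER17] for $q=2$ and from [BCC21, BKM20] in general. In a cycle sum, the coordinate of a term with scope $\{v\}$, or $\{v,u\}$ with $u\notin S$, telescopes to zero. Hence all vectors in $Y_v$ are supported as in (∗), and the trace determines $Y=\bigcup_{v\in S} Y_v$.

Every executed move has positive gain. So if the total gain of the window is at most $\varepsilon$, then

$$|w\cdot y|\le\varepsilon\qquad\text{for all }y\in Y. \tag{2}$$

Let $r=\dim\operatorname{span}Y$. For a move $\mu$, let $a_\mu$ be the maximum number of affinely independent vectors among the $\gamma_\mu(\sigma_t)$, where $t$ ranges over the steps of the window that execute $\mu$. If there are no such steps, $a_\mu=0$.

**Lemma 4.** *In a dense window, $r\ge1$, $\;|S|\le 8qr$, and $\sum_\mu a_\mu\le 9q^3r$.*

*Proof.* Put $d_v=\dim\operatorname{span}Y_v$. We first show that

$$\sum_{v\in S}d_v\le2r. \tag{3}$$

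Choose a set $F_v$ of $d_v$ coordinates onto which $\operatorname{span}Y_v$ projects bijectively. Let $(y_{v,e})_{e\in F_v}$ be the basis of $\operatorname{span}Y_v$ that projects to the standard basis. Each $e\in F_v$ has scope $\{v,u\}$ with $u\ne v$. Call $(v,e)$ *upward* if $u>v$, and *downward* otherwise.

The vectors of the upward pairs are linearly independent. To see this, take a nontrivial combination of them, and choose a pair $(v,e)$ with nonzero coefficient and with $v$ as large as possible. Only vectors belonging to $v$, or to the other variable $u>v$ of $e$, can be nonzero at $e$. Those belonging to $u$ have coefficient zero. Among those belonging to $v$, only $y_{v,e}$ is nonzero at $e$. So the combination is nonzero.

By symmetry, the vectors of the downward pairs are also independent. This proves (3).

A variable $v$ that moves at least $q$ times revisits a value, so $Y_v$ contains a cycle sum $y$. Since $w\cdot y>0$, we have $d_v\ge1$. Density and (3) now give $|S|/(4q)\le2r$, which proves the first two claims.

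Finally, $v$ has at most $q^2$ moves, and each satisfies $a_\mu\le1+d_v$. Thus

$$\sum_\mu a_\mu\le q^2(|S|+2r)\le q^2(8q+2)r\le9q^3r. \qquad ∎$$

The next lemma limits how often a gain can become much smaller than before. It is a variant of a lemma of Goemans used in Radzik's analysis of Newton's method [Rad98].

**Lemma 5.** *Let $y_1,\dots,y_s\in\{0,\pm1\}^m$, with $s\le L$, span a space of dimension at most $a$. Suppose that all $w\cdot y_i$ are nonzero and that $|w\cdot y_{i+1}|\le|w\cdot y_i|/L$ for $i<s$. Then $s\le3a$.*

*Proof.* The $L^s$ vectors $\sum_i b_iy_i$ with $b_i\in\{0,\dots,L-1\}$ are distinct. Indeed, if two coefficient sequences first differ at index $i$, then the inner products of their vectors with $w$ differ by at least

$$|w\cdot y_i|\Big(1-(L-1)\sum_{j=1}^{s-i}L^{-j}\Big)>0 .$$

A fixed set of at most $a$ coordinates determines every vector in the span. Each coordinate of our vectors is an integer of absolute value at most $L(L-1)$, so it has at most $L^3$ possible values. Hence $L^s\le L^{3a}$. ∎

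## 4. Reconstructing a slow window from residues

Divide the steps into consecutive *blocks* of length $L$. A block is *complete* if the run executes all of its steps. Put

$$\eta=\frac1{8L^2N^c}.$$

Under a noisy greedy rule, call a block *fragile* if, at one of its executed steps, two distinct improving moves have scores within $4\eta$ of each other. Under a priority rule, no block is fragile.

A block is *$\varepsilon$-bad* if it is complete, is not fragile, and has total gain at most $\varepsilon$.

For the rest of this section, fix the seed, the position of one block, and $\varepsilon>0$. Put $\Delta=3\varepsilon$.

Call $w$ *degenerate* if some move $\mu$, available in some state $\sigma$, has $0<|g_\mu(\sigma)|<\varepsilon q^{-n}$. There are at most $nq\cdot q^n$ pairs of a state and an available move. Every nonzero gain vector has an entry $\pm1$, so the corresponding gain has density at most $\phi$. Therefore

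$$\Pr[w\text{ is degenerate}]\le2nq\phi\varepsilon. \tag{4}$$

We will approximate gains by elements of the set

$$\Gamma=\{0\}\cup\{\pm\varepsilon(1+\eta/L)^{-j}:0\le j\le J\},\qquad J=\lceil 2Ln(\ln q)/\eta\rceil .$$

Its size is $N^{O(c)}$, independently of $\varepsilon$. Since $(1+\eta/L)^J\ge q^n$, for every real $g$ with $g=0$ or $\varepsilon q^{-n}\le|g|\le\varepsilon$ there is an $x\in\Gamma$ with

$$|x-g|\le(\eta/L)\,|g|. \tag{5}$$

### Certificates

A *certificate of rank $r\ge1$* consists of:

1. the first and last step of an interval inside the block;
2. a nonempty set $S$ of at most $8qr$ variables, and a label for the history at the start of the interval;
3. a list of at most $45q^3r$ *hints*, each either a *span hint* $(t,\mu)$ or a *value hint* $(t,\mu,x)$, where $t$ is a step of the block, $\mu$ is a move, and $x\in\Gamma$;
4. a set $F$ of $r$ terms.

The number of certificates of rank $r$ is at most

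$$L^2\cdot (n+1)^{8qr}N^{8cqr}\cdot\big(1+Lnq^2(|\Gamma|+1)\big)^{45q^3r}\cdot m^r\ \le\ P^r, \tag{6}$$

where $P=N^{O(cq^3)}$ does not depend on $r$, $\varepsilon$, the block or the seed.

### The decoder

The decoder is our witness procedure. It knows the functions $f_e$, the rule, the seed and $\varepsilon$. Its input is a certificate and the residues $w_e\bmod\Delta$ for $e\in[m]$. It has no other access to $w$.

For $y\in\mathbb Z^m$, let $\langle y\rangle$ be the number in $[-\Delta/2,\Delta/2)$ that is congruent to $w\cdot y$ modulo $\Delta$. The decoder can compute it, and

$$|w\cdot y|\le\varepsilon\quad\Longrightarrow\quad\langle y\rangle=w\cdot y. \tag{7}$$

The decoder reads the initial values on $S$ from the label and simulates the interval on $S$ only. For each move $\mu$ of a variable in $S$, it keeps a set $T_\mu$ of steps, initially empty, and a real *offset* $o_\mu$, initially undefined.

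Call $\mu$ *visible* at step $t$ if it is available, $T_\mu\ne\emptyset$, and $\gamma_\mu(\sigma_t)$ lies in the affine hull of $\{\gamma_\mu(\sigma_s):s\in T_\mu\}$. With $s_0=\min T_\mu$, the last condition says that

$$\gamma_\mu(\sigma_t)-\gamma_\mu(\sigma_{s_0})=\sum_{s\in T_\mu\setminus\{s_0\}}\lambda_s\big(\gamma_\mu(\sigma_s)-\gamma_\mu(\sigma_{s_0})\big) \tag{8}$$

for some reals $\lambda_s$. By (∗), the decoder can test this and find the coefficients without knowing the values outside $S$. For a visible move it defines

$$\delta_\mu(t)=\sum_{s\in T_\mu\setminus\{s_0\}}\lambda_s\big\langle\gamma_\mu(\sigma_s)-\gamma_\mu(\sigma_{s_0})\big\rangle .$$

At step $t$, the decoder does the following.

1. For each span hint $(t,\mu)$, check that $\mu$ is available and not visible, and add $t$ to $T_\mu$. The check keeps the recorded vectors affinely independent, so the coefficients in (8) are unique.
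2. For each value hint $(t,\mu,x)$, set $o_\mu=x-\delta_\mu(t)$.
3. For each visible move, compute the *estimate* $\hat g_\mu=o_\mu+\delta_\mu(t)$. The *candidates* are the visible moves with positive estimate.
4. Under a priority rule, execute the first candidate in the rule's order, which is known by locality. Under a noisy greedy rule, execute the candidate that maximizes $\ln\hat g_\mu+\xi_{t,\mu}$.

The decoder aborts if a check fails or an instruction is undefined. Otherwise it outputs a trace, which determines a set $Y$ of relations as in Section 3.

A certificate is *valid for $w$* if the decoder does not abort and its output satisfies:

- **(V1)** $|w\cdot y|\le\varepsilon$ for all $y\in Y$;
- **(V2)** the restrictions $y|_F$, for $y\in Y$, span $\mathbb R^F$.

The decoder performs finitely many arithmetic operations and comparisons, so validity is a measurable event.

**Lemma 6.** *If the block is $\varepsilon$-bad and $w$ is not degenerate, then some certificate is valid for $w$.*

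*Proof.* By Lemma 3, the block contains a dense window. Let $Y$ be its set of relations and $r$ the rank of $Y$. Put into the certificate the endpoints of this window, its set $S$, the true label, and $r$ coordinates $F$ that satisfy (V2).

By (2), it remains to choose at most $45q^3r$ hints that make the decoder output the true trace.

*Choice of hints.* Suppose that the decoder has followed the true run up to step $t$.

First, if the true move $\mu_t$ is not visible, issue the span hint $(t,\mu_t)$. Thus $T_\mu$ only ever contains steps that execute $\mu$, and the differences on the right of (8) belong to $Y$. By (2) and (7), every visible move satisfies

$$\delta_\mu(t)=g_\mu(\sigma_t)-g_\mu(\sigma_{s_0}).$$

This identity is exact, however large the coefficients $\lambda_s$ are. Consequently, the error of an estimate is

$$\hat g_\mu-g_\mu(\sigma_t)=o_\mu-g_\mu(\sigma_{s_0}). \tag{9}$$

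It changes only when $\mu$ receives a value hint.

Second, consider each visible move $\mu$, and write $g=g_\mu(\sigma_t)$. If $o_\mu$ is undefined, or if the error (9) exceeds $\eta|g|$ in absolute value, issue a value hint $(t,\mu,x)$ with $x$ as in (5).

We check that such an $x$ exists. The first value hint for $\mu$ occurs at its first execution in the window, when $0<g\le\varepsilon$. For a later hint, let $g'$ be the true gain at the preceding value hint for $\mu$. That hint left an error of at most $(\eta/L)|g'|$, and the error has not changed since. Hence

$$|g|<|g'|/L. \tag{10}$$

By induction, $|g|\le\varepsilon$ at every value hint. Since $w$ is not degenerate, (5) applies.

*Correctness.* After these hints, $\mu_t$ is visible, and every visible move satisfies

$$|\hat g_\mu-g_\mu(\sigma_t)|\le\eta\,|g_\mu(\sigma_t)| .$$

So all candidates are improving moves, and $\mu_t$ is a candidate.

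Under a priority rule, $\mu_t$ is first among all improving moves, and therefore first among the candidates. Under a noisy greedy rule, the estimated score of each candidate is within $2\eta$ of its true score. The block is not fragile, so the true score of $\mu_t$ exceeds that of every other improving move by more than $4\eta$. In both cases the decoder executes $\mu_t$.

*Number of hints.* The gain vectors at the span hints for $\mu$ are affinely independent, and they belong to executions of $\mu$. So there are at most $a_\mu$ span hints for $\mu$.

The gain vectors at the value hints for $\mu$ lie in the affine hull of these vectors. They therefore span a linear space of dimension at most $a_\mu$. There is at most one value hint for $\mu$ per step, so at most $L$ in all. By (10), their gains decrease in absolute value by a factor of at least $L$ each time, and only the last can be zero. Lemma 5 bounds their number by $3a_\mu+1$.

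A move with $a_\mu=0$ is never visible and receives no hints. Every other move receives at most $4a_\mu+1\le5a_\mu$ hints. By Lemma 4, the total is at most $45q^3r$. ∎

**Lemma 7.** *A fixed certificate of rank $r$ is valid with probability at most $(\phi\Delta)^r$.*

*Proof.* Fix the weights outside $F$. Let $E\subseteq\mathbb R^F$ be the set of values of $w|_F$ for which the certificate is valid. We claim that no two distinct points of $E$ are congruent modulo the lattice $\Delta\mathbb Z^F$.

Suppose that the certificate is valid for both $w$ and $w'=w+\Delta z$, where $z\in\mathbb Z^m$ is supported on $F$. These vectors have the same residues, so the decoder produces the same set $Y$ for both. For $y\in Y$, condition (V1) gives

$$\Delta\,|z\cdot y|=|w'\cdot y-w\cdot y|\le2\varepsilon<\Delta .$$

As $z\cdot y$ is an integer, it is zero. Now (V2) forces $z=0$, which proves the claim.

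Cut $E$ along the lattice cubes and translate the pieces into $[0,\Delta)^F$. By the claim, the translated pieces are disjoint. Hence $E$ has volume at most $\Delta^r$. By independence, the conditional density of $w|_F$ is at most $\phi^r$, and the lemma follows. ∎

## 5. Proof of Theorem 2

**Proposition 8.** *Let $Q=2nq+6P$. For every $\varepsilon>0$, each fixed block is $\varepsilon$-bad with probability at most $Q\phi\varepsilon$.*

*Proof.* If $3P\phi\varepsilon>1/2$, the stated bound exceeds $1$. Otherwise, condition on the seed, which does not change the distribution of $w$. By (4), (6) and Lemmas 6 and 7, the probability is at most

$$2nq\phi\varepsilon+\sum_{r\ge1}(3P\phi\varepsilon)^r\le(2nq+6P)\,\phi\varepsilon .$$

Now average over the seed. ∎

Next we bound the number of fragile blocks under a noisy greedy rule. Condition on $w$ and on the noise used before step $t$. This determines $\sigma_t$, if the run gets that far. There are at most $(nq)^2/2$ pairs of improving moves, and each pair has scores within $4\eta$ with probability at most $8\eta N^c$. So step $t$ makes its block fragile with probability at most

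$$4(nq)^2\eta N^c=\frac1{8L}.$$

Thus each block is fragile with probability at most $1/8$, conditionally on $w$ and the noise of earlier blocks. For every integer $T\ge1$, it follows that

$$\Pr[\text{at least }2T\text{ of the first }4T\text{ blocks are fragile}]\le\binom{4T}{2T}8^{-2T}\le4^{-T}. \tag{11}$$

For priority rules, (11) is trivial.

Let $Z$ be the number of complete blocks. Fix $T\ge1$ and set $\varepsilon=m/T$. The objective increases by at most $m$ over the whole run, so fewer than $T$ blocks gain more than $\varepsilon$.

If $Z\ge4T$, then either the event in (11) occurs, or at least $T$ of the first $4T$ blocks are $\varepsilon$-bad. Proposition 8 and Markov's inequality give

$$\Pr[Z\ge4T]\le4^{-T}+\frac{4T\cdot Q\phi\varepsilon}{T}\le\frac{5Q\phi m}{T}.$$

Since $Z<q^n$,

$$\mathbb E[Z]\le3+4\sum_{T=1}^{q^n}\Pr[Z\ge4T]\le3+20\,Q\phi m\,(1+n\ln q).$$

The run has fewer than $L(Z+1)$ steps. As $\phi\ge1/2$, $L<N^4$ and $Q=N^{O(cq^3)}$, its expected length is at most $\phi\,N^{O(cq^3)}$. This proves Theorem 2, and with it Theorem 1. ∎
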